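\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Weil-Petersson Geodesic Rays and Their Ending Laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newenvironment{rmk}{\par\smallskip\noindent{\bf Remark}\ }{\par\smallskip}
\newenvironment{pf}{\par\smallskip\noindent{\bf Proof}\ }{\hfill Q.E.D.\par\smallskip}

\newcommand{\T}{\mathcal{T}}
\newcommand{\Tb}{\overline{\mathcal{T}}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\e}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
We ask how far a Weil-Petersson geodesic ray is determined by its ending lamination. Every minimal filling lamination is shown to be the ending lamination of a ray. Such a lamination always determines the ray, up to asymptote class, exactly when the Teichm\"uller space has complex dimension at most three. In each higher dimension, one uniquely ergodic filling lamination is shared by a whole simplex of linearly diverging rays.
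\end{abstract}

\section{Introduction}

The Teichm\"uller rays issuing from a Riemann surface are parametrized by projective measured laminations~\cite{HM}. Seeking a counterpart for the Weil-Petersson metric, Brock, Masur and Minsky~\cite{BMM1} attached an \emph{ending lamination} to each Weil-Petersson ray. They proposed these laminations, possibly in a refined form, as parameters for the asymptote classes of rays; see also~\cite{Mo1,Mo2}. Some refinement is needed for laminations with several components, since a ray can progress at different speeds in disjoint subsurfaces. For minimal filling laminations there is no such evident obstruction. In this paper we settle both the existence and the uniqueness question for them.

Let $\xi$ be the complex dimension of the Teichm\"uller space. We show that every minimal filling lamination is the ending lamination of a ray from any given point (Theorem~\ref{exist}), and that this ray is unique if $\xi\le3$ (Theorem~\ref{unique}). The main result is that uniqueness fails for every surface with $\xi\ge4$, and so for every closed surface of genus at least three. On such a surface there is a minimal filling lamination shared by a family of linearly diverging rays of dimension $\lfloor \xi/2\rfloor-1$ (Theorem~\ref{main}). The lamination is uniquely ergodic. Hence uniqueness cannot be restored by recording a transverse measure, or the limit of the ray in Thurston's compactification.

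The earlier results known to us require a hypothesis on the ray, the lamination or the surface. Brock, Masur and Minsky~\cite{BMM1} proved uniqueness for rays that recur to a compact part of moduli space. Modami~\cite{Mo2} proved it for narrow end invariants with bounded annular coefficients. Brock and Masur~\cite{BM} studied the boundary at infinity in the Gromov hyperbolic cases, and our Theorem~\ref{unique} is a short deduction from their relative hyperbolicity theorem. Rays with prescribed laminations were constructed under combinatorial hypotheses in~\cite{BMM2,Mo1,BrMo,BLMR}.

Our method comes from Yamada's paper~\cite{Y}, which treats the Weil-Petersson completion as a stratified CAT(0) space; see also Daskalopoulos and Wentworth~\cite{DW} and Wolpert~\cite{Wo2}. We build nearly straight paths entirely inside the frontier, out of products of pseudo-Anosov axes. The CAT(0) inequality straightens them into rays. Geodesics do not refract at the frontier, so these rays lie in the Teichm\"uller space itself. Finally, a Dehn twist fixes a frontier stratum pointwise, and this lets us make the lamination uniquely ergodic without changing any length or angle along the paths.

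The model for the example is the work of Croke and Kleiner~\cite{CK} on graph manifolds, where rays with one itinerary can fill an arc of the Tits boundary. Paths through frontier strata and large Dehn twists were used to build Weil-Petersson rays in~\cite{Br2,BLMR}. The existence theorem rests on a result of Caprace and Lytchak~\cite{CL}.

\section{Background}

Let $\Sigma$ be an oriented surface of genus $g$ with $n$ punctures, with $\xi=\xi(\Sigma)=3g-3+n\ge1$. A \emph{curve} is an isotopy class of essential, nonperipheral simple closed curves. Write $\T=\T(\Sigma)$ for the Teichm\"uller space, $d$ for the Weil-Petersson distance, $\Tb$ for the completion, and $\partial\T=\Tb\setminus\T$. For a multicurve $C$, the stratum $\T_C$ consists of the surfaces with nodes exactly at $C$, and $\Tb_C$ is its closure.

Geodesics have unit speed and rays have infinite length. Two rays are \emph{asymptotic} if they stay a bounded distance apart, and $\partial_\infty$ denotes the set of asymptote classes. We use~\cite{BH} for elementary CAT(0) geometry. We write $\ML$ and $\PML$ for the measured and projective measured laminations, $i$ for intersection number, and $\ell_\mu(X)$ for hyperbolic length.

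We rely on the following facts. For the first three see~\cite{Ma,Y,DW,Wo2}.

\begin{description}
\item[(W1)] $\Tb$ is a complete CAT(0) space. Its subset $\T$ is convex and has negative sectional curvature. Each $\Tb_C$ is convex, and is the metric product of the $\Tb(Y)$ over the components $Y$ of $\Sigma\setminus C$, a pair of pants contributing a point. The Dehn twist $T_\alpha$ fixes $\Tb_\alpha$ pointwise.
\item[(W2)] A geodesic segment starting in $\T$ lies in $\T$, except possibly for its last point. In particular a ray of $\Tb$ starting in $\T$ lies in $\T$.
\item[(W3)] A pseudo-Anosov mapping class translates a complete geodesic of $\T$ by a positive distance. We call any unit speed parametrization of such a geodesic an \emph{axis}.
\item[(W4)] The length $\ell_\mu(X)$ is continuous on $\ML\times\T$, and convex along geodesics~\cite{Wo1}. For a curve $\alpha$ it extends continuously to a map $\Tb\to[0,\infty]$, which vanishes on $\Tb_\alpha$ and is finite on $\T_C$ if $i(\alpha,C)=0$.
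\item[(W5)] Fix a Bers constant $L$, so that every point has a pants decomposition by curves of length at most $L$. Choosing one for each point gives a quasi-isometry from $\Tb$ to the pants graph~\cite{Br1}.
\item[(W6)] Compact subsets of asymptotic cones of $\Tb$ have topological dimension at most $\lfloor(\xi+1)/2\rfloor$~\cite{BeM}.
\end{description}

By (W2) and (W4), for $X\in\T$ and $Z\in\Tb_\alpha$ we have
\begin{equation}\label{mono}
\ell_\alpha\le\ell_\alpha(X)\quad\text{on the segment }[X,Z].
\end{equation}
The collar lemma gives a positive decreasing function $w$, with $w(s)\to\infty$ as $s\to0$, such that
\begin{equation}\label{collar}
w(\ell_\alpha(X))\,i(\alpha,\mu)\le\ell_\mu(X).
\end{equation}

We also need subsurface projections. Let $W$ be an essential subsurface with $\xi(W)\ge1$. A curve \emph{cuts} $W$ if it cannot be isotoped off $W$. For curves $\alpha,\beta$ cutting $W$, let $d_W(\alpha,\beta)$ be the diameter of the union of their projections to the curve graph of $W$. This satisfies the triangle inequality. There is a constant $B>0$ for which the following hold.

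\begin{description}
\item[(S1)] If $\alpha,\beta$ cut $W$ and $i(\alpha,\beta)=0$, then $d_W(\alpha,\beta)\le B$~\cite{MM2}.
\item[(S2)] Suppose a boundary curve $\alpha$ of $W$ cuts $W'$, and a boundary curve $\alpha'$ of $W'$ cuts $W$. If $\beta$ cuts both, then $d_W(\beta,\alpha')\le B$ or $d_{W'}(\beta,\alpha)\le B$. This is Behrstock's inequality~\cite{Be,Man}.
\item[(S3)] If $\phi$ is pseudo-Anosov on $W$ and $\alpha,\beta$ are curves in $W$, then $d_W(\alpha,\phi^N\beta)\to\infty$ as $N\to\infty$~\cite{MM1}.
\end{description}

Next we recall the definition from~\cite{BMM1}. Let $r$ be a ray in $\T$. A \emph{Bers curve} of $r$ has length at most $L$ at some point of $r$. A \emph{pinching curve} has length tending to zero along $r$. An \emph{ending measure} is a limit in $\PML$ of distinct Bers curves. Ending measures exist, since there are infinitely many Bers curves by (W5). The \emph{ending lamination} $\lambda(r)$ is the union of the pinching curves and the supports of the ending measures.

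The support $\lambda$ of a measured lamination $\mu$ is \emph{minimal filling} if each leaf is dense in $\lambda$ and $\lambda$ crosses every curve. In that case every nonzero $\nu\in\ML$ with $i(\mu,\nu)=0$ has support $\lambda$. The criterion below is essentially contained in~\cite{BMM1}; we give the short argument.

\begin{prop}\label{crit}
Let $\mu$ have minimal filling support $\lambda$, and suppose $\ell_\mu$ is bounded along a ray $r$ in $\T$. Then $\lambda(r)=\lambda$. If $\lambda$ is uniquely ergodic, then $r$ converges to $[\mu]$ in Thurston's compactification.
\end{prop}

\begin{pf}
By (\ref{collar}) there is no pinching curve, and $i(\beta,\mu)$ is bounded over all Bers curves $\beta$. If the $\beta_m$ are distinct Bers curves and $c_m\beta_m\to\nu\ne0$, then $c_m\to0$, so $i(\nu,\mu)=0$. Thus every ending measure has support $\lambda$.

If $r(t_m)\to[\nu]$ in Thurston's compactification, then $c_m\ell_\mu(r(t_m))\to i(\nu,\mu)$ for some $c_m\to0$. Again $i(\nu,\mu)=0$, which gives the second statement.
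\end{pf}

\section{Broken Geodesics of Small Turning}

A \emph{broken geodesic} is a unit speed path $\gamma$ which is geodesic between the members of a locally finite set of times. Its \emph{turning} $\tau(t)$ is $\pi$ minus the Alexandrov angle at $\gamma(t)$ between the backward and forward directions. Equivalently,
\begin{equation}\label{turn}
\cos\frac{\tau(t)}2=\lim_{h\to0^+}\frac{d(\gamma(t-h),\gamma(t+h))}{2h}.
\end{equation}
The \emph{total turning} is the sum of the $\tau(t)$. Our first estimate is of a kind familiar from the study of total curvature; compare~\cite{MaL}.

\begin{prop}\label{straight}
Let $\gamma:[t_0,\infty)\to\Tb$ be a broken geodesic of finite total turning, and let $X\in\Tb$. Then the segments $[X,\gamma(t)]$ converge to a ray $r$, and $d(\gamma(t),r(t))=o(t)$.
\end{prop}

\begin{pf}
Fix $0<\e<\pi/2$, and choose $a$ so that the total turning after time $a$ is at most $\e$. We first show that
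\begin{equation}\label{progress}
d(\gamma(a),\gamma(t))\ge d(\gamma(s),\gamma(t))+(s-a)\cos\e
\qquad(a\le s\le t).
\end{equation}
Take a subdivision $a=u_0<\dots<u_m=t$ containing $s$ and all the break points, and put $z_l=\gamma(u_l)$. Let $\beta_l$ be the angle at $z_l$ between $z_{l+1}$ and $z_m$, so that $\beta_{m-1}=0$.

Suppose that $z_l\ne z_m$ and $\beta_l\le\sum_{l<q<m}\tau(u_q)$. The angle at $z_l$ between $z_{l-1}$ and $z_m$ is at least $\pi-\tau(u_l)-\beta_l\ge\pi-\e$. The CAT(0) law of cosines gives
\[
d(z_{l-1},z_m)\ge d(z_l,z_m)+(u_l-u_{l-1})\cos\e .
\]
The angles of a triangle sum to at most $\pi$, so also $\beta_{l-1}\le\tau(u_l)+\beta_l$. By downward induction the displayed inequality holds for all $1\le l<m$, and it is trivial for $l=m$. Summing gives (\ref{progress}).

Put $D(t)=d(X,\gamma(t))$. Taking $s=t$ in (\ref{progress}), with $\e$ arbitrary, shows that $D(t)/t\to1$. Let $\omega(s,t)$ be the Euclidean comparison angle at $X$ between $\gamma(s)$ and $\gamma(t)$. Then $d(\gamma(s),\gamma(t))\ge D(t)-D(s)\cos\omega(s,t)$, so (\ref{progress}) yields
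\[
D(s)\cos\omega(s,t)\ge(s-a)\cos\e-D(a).
\]
Hence $\omega^*(s)=\sup_{t\ge s}\omega(s,t)$ tends to zero.

For $t\ge s$, the points at distance $u$ from $X$ on $[X,\gamma(s)]$ and $[X,\gamma(t)]$ are within $u\,\omega^*(s)$ of each other. By completeness the segments converge to a ray $r$, and $d(\gamma(s),r(D(s)))\le D(s)\omega^*(s)=o(s)$.
\end{pf}

The next statement uses the fact that an axis lies in $\T$, where the curvature is strictly negative. It is a periodic version of the Gauss-Bonnet argument of~\cite{BMM1}.

\begin{prop}\label{axis}
Let $\phi$ be pseudo-Anosov, let $x_0$ lie on its axis, and put $x_m=\phi^mx_0$. Let $\alpha$ be a curve and let $\eta\in\partial_\infty\Tb_\alpha$. Denote by $\theta_m$ the angle at $x_m$ between $x_{m+1}$ and $\eta$. Then $\theta_m\to\pi$ as $m\to+\infty$, and $\theta_m\to0$ as $m\to-\infty$.
\end{prop}

\begin{pf}
It suffices to prove the first limit, since the second is the first for $\phi^{-1}$. Let $\rho_m$ be the ray from $x_m$ to $\eta$, which lies in $\T$ by (W2). The ray $\rho_0$ is a limit of segments ending in $\Tb_\alpha$, so $\ell_\alpha$ is bounded on it by (\ref{mono}). On the other hand $\ell_\alpha(x_m)=\ell_{\phi^{-m}\alpha}(x_0)\to\infty$. Thus $\rho_0$ is not the forward half of the axis, and $\theta_0>0$.

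Call $\pi$ minus the angle sum of a triangle its \emph{defect}. Defects are nonnegative. If a triangle is divided by a segment from a vertex to the opposite side, the defects of the two parts sum to at most the original defect, by the triangle inequality for angles.

Choose $s_0>0$ such that $\exp(s_0v)$ is defined in $\T$ for all unit vectors $v$ at $x_0$. For $v$ not pointing toward $x_1$, let $\delta(v)$ be the defect of the triangle $x_0,x_1,\exp(s_0v)$. This is continuous in $v$. It is positive if $v$ is not tangent to the axis, since otherwise the triangle would span a flat region in $\T$~\cite[II.2.9]{BH}.

Let $v_m$ be the image under $\phi^{-m}$ of the initial vector of $\rho_m$, and suppose $\theta_m>0$. For $R>s_0$, the triangle $x_m,x_{m+1},\rho_m(R)$ has defect at least $\delta(v_m)$. Its angle at $x_m$ is $\theta_m$, and its angle at $x_{m+1}$ tends to $\pi-\theta_{m+1}$ as $R\to\infty$. Therefore
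\[
\theta_{m+1}-\theta_m\ge\delta(v_m).
\]
So $\theta_m$ is nondecreasing for $m\ge0$. If its limit were less than $\pi$, the $v_m$ would lie in a compact set on which $\delta>0$. The sequence $\theta_m$ would then be unbounded, which is absurd.
\end{pf}

We can now pass from one frontier axis to another with almost no turning.

\begin{prop}\label{switch}
Let a curve $e$ divide a surface $W$ into a pair of pants and a surface $Y$ with $\xi(Y)\ge1$. Let $\sigma:\R\to\T_e=\T(Y)$ be an axis. Fix two punctures of $W$ and numbers $A,D,\e>0$. Then there are
\begin{itemize}
\item a curve $e'$ cutting off a pair of pants containing the two punctures, with $d_W(e,e')\ge D$,
\item an axis $\sigma':\R\to\T_{e'}$ and numbers $A\le a<b$,
\item a broken geodesic $c:\R\to\Tb(W)$ of total turning less than $\e$,
\end{itemize}
such that $c=\sigma$ on $(-\infty,a]$ and $c=\sigma'$ on $[b,\infty)$.
\end{prop}

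\begin{pf}
Take a curve $e''$ cutting off a pair of pants containing the two punctures, and an axis $\sigma''$ in $\T_{e''}$. Take a pseudo-Anosov class $\phi$ of $W$ fixing every puncture, and points $x_m=\phi^mx_0$ on its axis.

By Proposition~\ref{axis}, there is a point $x=x_m$ at which the direction to $\sigma(-\infty)$ is within $\e/4$ of the backward direction of the axis. For large $N$, the direction from $x_{m-N}$ to $\sigma''(+\infty)$ is within $\e/4$ of the forward direction. Put $e'=\phi^Ne''$ and $\sigma'=\phi^N\sigma''$, taking $N$ so large that also $d_W(e,e')\ge D$, by (S3). The angle at $x$ between $\sigma(-\infty)$ and $\sigma'(+\infty)$ then exceeds $\pi-\e/2$.

Let $c$ follow $\sigma$ as far as $\sigma(-s)$, go straight to $x$, go straight to $\sigma'(s)$, and then follow $\sigma'$. For large $s$ the turning at $x$ is less than $\e/2$. The turning at $\sigma(-s)$ is at most the angle there between $\sigma(0)$ and $x$, which tends to zero by comparison. The same holds at $\sigma'(s)$. Fix $s$ large and shift the parameter of $\sigma'$ to agree with that of $c$. This gives everything except $a\ge A$.

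Let $\psi$ be a pseudo-Anosov class of $Y$ which fixes the punctures and translates $\sigma$ forward by $l>0$. Extend it to $W$ by the identity on the pair of pants. Replace $e'$, $c(u)$ and $\sigma'(u)$ by $\psi^qe'$, $\psi^qc(u-ql)$ and $\psi^q\sigma'(u-ql)$. This adds $ql$ to $a$ and $b$, and preserves the other properties.
\end{pf}

\section{Chains of Flats in the Frontier Set $\partial\T$}

In this section $\xi\ge4$ and $k=\lfloor\xi/2\rfloor\ge2$. A \emph{chain} consists of curves $e_j$, indices $p(j)\in\{1,\dots,k\}$, numbers $1\le a_j<b_j$, isometric embeddings $F_j:\R^k\to\Tb_{e_j}$, and maps $G_j:\R^k\to\Tb$, for $j\ge1$, such that:
\begin{description}
\item[(C1)] $a_{j+1}\ge(j+1)b_j$;
\item[(C2)] $G_j(u)=F_j(u)$ if $u_{p(j)}\le a_j$, and $G_j(u)=F_{j+1}(u)$ if $u_{p(j)}\ge b_j$;
\item[(C3)] for each unit vector $v$ with positive coordinates, $t\mapsto G_j(tv)$ is a broken geodesic of total turning at most $2^{-j}$.
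\end{description}
Two curves \emph{fill} if no curve has zero intersection with both. In that case no nonzero measured lamination has zero intersection with both.

\begin{prop}\label{chain}
There is a chain in which, for every $j$, the curves $e_j$ and $e_{j'}$ fill for some $j'>j$.
\end{prop}

\begin{pf}
The plan is to divide $\Sigma$ into $k$ pieces and one spare pair of pants, and to pass the pair of pants from piece to piece.

Cut $g$ one-holed tori off $\Sigma$. The remaining sphere has $g+n\ge3$ holes, and we divide it into a row of $g+n-2$ pairs of pants. If $g>0$, let the last one be adjacent to a torus. Call the first one $P_1$, and group the others in consecutive pairs. If the last is left over, merge it with an adjacent piece other than $P_1$. Since $g+\lfloor(g+n-3)/2\rfloor=k$, we obtain a multicurve $C_1$ of separating curves with complementary pieces
\[
Y_1^1,\dots,Y_1^k,\ P_1,\qquad \xi(Y_1^p)\ge1 .
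\]
Choose an axis $\sigma_1^p$ in each $\T(Y_1^p)$, and a curve $e_1\in C_1$ on the boundary of $P_1$. Order $C_1$ arbitrarily by age. Each curve created later will be younger than all the earlier ones.

Suppose we have such data $C_j,Y_j^p,P_j,\sigma_j^p,e_j$. Let $p=p(j)$ be the index of the piece across $e_j$ from $P_j$, and put
\[
W_j=Y_j^p\cup e_j\cup P_j .
\]
Call the oldest curve of $C_j\setminus\{e_j\}$ the \emph{target}. Let $e_{j+1}$ be the boundary curve of $W_j$ which either is the target or separates $W_j$ from it.

Regard the boundary curves of $W_j$ as punctures. Apply Proposition~\ref{switch} to $W_j,e_j,\sigma_j^p$ and two punctures, one of which is $e_{j+1}$. Take $D=5B$, $\e=2^{-j}$ and $A=jb_{j-1}$, where $b_0=1$. We obtain a curve $e_j'$, an axis $\sigma_{j+1}^p$, numbers $a_j<b_j$ and a broken geodesic $c_j$, with
\begin{equation}\label{large}
d_{W_j}(e_j,e_j')\ge5B .
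\end{equation}
The curve $e_j'$ divides $W_j$ into a piece $Y_{j+1}^p$ and a pair of pants $P_{j+1}$, which has $e_{j+1}$ on its boundary. Form $C_{j+1}$ by removing $e_j$ from $C_j$ and adding $e_j'$. Its curves are again separating. Keep the other pieces and their axes unchanged. This completes step $j$.

Using the product structures of $\T_{C_j}$ and $\Tb_{C_j\setminus\{e_j\}}$, define
\[
F_j(u)=\big(\sigma_j^q(u_q)\big)_{1\le q\le k},\qquad
G_j(u)=\Big(c_j(u_p),\big(\sigma_j^q(u_q)\big)_{q\ne p}\Big).
\]
By (W1), $F_j$ is an isometric embedding. Properties (C1) and (C2) hold by construction. If $c_j$ turns by $\tau$ at $tv_p$, then by (\ref{turn}) the turning $\tau'$ of $G_j(tv)$ satisfies
\[
\cos^2(\tau'/2)=v_p^2\cos^2(\tau/2)+1-v_p^2\ge\cos^2(\tau/2).
\]
This proves (C3).

Every curve of every $C_j$ is removed at some step. Indeed, until the target is removed it remains the target, and the number of curves separating it from $W_j$ drops at each step. Also, each curve has only finitely many older ones.

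Now fix $m$, and choose $l\ge m$ so that all curves of $C_m$ are removed during steps $m,\dots,l$. We claim that for $m\le j\le l$ both $e_m$ and $e_l'$ cut $W_j$, and
\begin{equation}\label{near}
d_{W_j}(e_m,e_j)\le B,\qquad d_{W_j}(e_j',e_l')\le B .
\end{equation}
Note that $e_j'$ is a boundary curve of $W_{j+1}$ cutting $W_j$, while $e_{j+1}$ is a boundary curve of $W_j$ cutting $W_{j+1}$.

The assertion about $e_m$ is trivial for $j=m$. If it holds for $j$, then $d_{W_j}(e_m,e_j')\ge4B$ by (\ref{large}). By (S1), $e_m$ crosses $e_j'$, and so it cuts $W_{j+1}$. Then (S2) gives $d_{W_{j+1}}(e_m,e_{j+1})\le B$. The assertion about $e_l'$ follows by the same induction, run downward from $j=l$. This proves the claim.

By (\ref{large}) and (\ref{near}), $d_{W_j}(e_m,e_l')\ge3B$ for $m\le j\le l$. Suppose a curve $\beta$ has zero intersection with both $e_m$ and $e_l'$. By (S1), it cuts none of $W_m,\dots,W_l$. Each curve of $C_m$ is a nonperipheral curve in one of these subsurfaces, so $\beta$ neither crosses $C_m$ nor belongs to it. Hence $\beta$ is a nonperipheral curve in some piece $Y_m^p$.

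That piece stays unchanged until it is included in some $W_j$. This happens no later than the removal of one of its boundary curves, hence by step $l$. Then $\beta$ cuts $W_j$, a contradiction. Thus $e_m$ and $e_l'$ fill. Finally $e_l'=e_{j'}$, where $j'>l$ is the step at which $e_l'$ is removed.
\end{pf}

A chain can be bent along any of its flats by a Dehn twist, at no cost in the Weil-Petersson metric. We use this freedom to control the limit of the curves $e_j$.

\begin{prop}\label{twist}
There is a chain for which a subsequence of the $e_j$ converges in $\PML$ to a point $[\mu]$ whose support is minimal filling and uniquely ergodic.
\end{prop}

\begin{pf}
Start with the chain of Proposition~\ref{chain}. Choose $1=j_1<j_2<\cdots$ so that consecutive curves $\alpha_m=e_{j_m}$ fill. Given integers $K_m$, put
\[
h_m=T_{\alpha_1}^{K_1}\cdots T_{\alpha_m}^{K_m},\qquad h_0=1 .
\]
For $j_m\le j<j_{m+1}$, replace $e_j,F_j,G_j$ by their images under $h_m$. By (W1) we have $h_mF_{j_m}=h_{m-1}F_{j_m}$, so (C2) is preserved. The result is therefore a chain, and its curve of index $j_m$ is $h_{m-1}\alpha_m$. It remains to choose the $K_m$.

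Fix a metric on $\PML$. For $\nu\in\PML$, let $Z(\nu)$ be the compact set of points having zero intersection with $\nu$. It contains $\nu$. Put $U_1=\PML$. For each $m$, choose a compact neighborhood $U_{m+1}$ of $Z(\alpha_{m+1})$ disjoint from $Z(\alpha_m)$. By compactness and the continuity of $i$, the point $\alpha_m$ has a neighborhood $N_m$ such that
\begin{equation}\label{zero}
Z(\nu)\subset U_m\quad\text{for all }\nu\in N_m .
\end{equation}
In particular $N_m\subset U_m$.

For curves $\alpha,\beta$ and $\nu\in\ML$ we have the standard estimate~\cite{FLP}
\[
\big|\,i(T_\alpha^K\nu,\beta)-|K|\,i(\nu,\alpha)\,i(\alpha,\beta)\,\big|\le i(\nu,\beta).
\]
It shows that $T_{\alpha_m}^K$ converges to the constant $\alpha_m$, uniformly on $U_{m+1}$, as $K\to\infty$. We may thus choose $K_1,K_2,\dots$ in turn so that
\[
T_{\alpha_m}^{K_m}U_{m+1}\subset N_m,\qquad \operatorname{diam}(h_mU_{m+1})<1/m .
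\]
The compact sets $V_m=h_{m-1}U_m$ are nested and shrink to a point $[\mu]$. Since $h_{m-1}\alpha_m\in V_m$, these curves converge to $[\mu]$.

For every $m$ we have $[\mu]\in V_{m+1}\subset h_{m-1}N_m$, so $Z(\mu)\subset V_m$ by (\ref{zero}). Hence $Z(\mu)=\{[\mu]\}$. Every measure carried by the support of $\mu$ lies in $Z(\mu)$, so that support is minimal and uniquely ergodic. It is not a curve, because when $\xi\ge2$ every curve is disjoint from another one. Therefore $Z(\mu)$ contains no curve, and the support is filling.
\end{pf}

\section{Weil-Petersson Rays with a Given Ending Lamination}

We begin with existence, which holds on every surface.

\begin{thm}\label{exist}
For every minimal filling lamination $\lambda$ there is a point $\eta\in\partial_\infty\Tb$ such that, for each $X\in\T$, the ray from $X$ to $\eta$ lies in $\T$ and has ending lamination $\lambda$.
\end{thm}

\begin{pf}
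We use a theorem of Caprace and Lytchak~\cite[Theorem 1.1]{CL}. Consider a complete CAT(0) space whose asymptotic cones have uniformly bounded geometric dimension. If a nested family of nonempty closed convex subsets has empty intersection, then their boundaries at infinity have a common point. The geometric dimension of a CAT(0) space is the supremum of the topological dimensions of its compact subsets~\cite{Kle}. So the theorem applies to $\Tb$, by (W6).

Let $\mu$ have support $\lambda$. For $s>0$, let $H_s$ be the closure in $\Tb$ of $\{X\in\T:\ell_\mu(X)\le s\}$. It is convex by (W4). It is nonempty, because the extremal length of $\mu$, and hence its hyperbolic length, tends to zero along a Teichm\"uller ray determined by $\mu$.

Suppose a point of some stratum $\T_C$ (possibly $C=\emptyset$) lies in every $H_s$. It is then a limit of points $X_m\in\T$ with $\ell_\mu(X_m)\to0$. Any curve $\alpha$ with $i(\alpha,C)=0$ has bounded length on the $X_m$. By (\ref{collar}) we get $i(\alpha,\mu)=0$, a contradiction.

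So there is a point $\eta$ in every $\partial_\infty H_s$. The ray from $X$ to $\eta$ lies in $\T$ by (W2). It also lies in the closed convex set $H_s$ for $s=\ell_\mu(X)$. Proposition~\ref{crit} finishes the proof.
\end{pf}

In low dimensions the product regions are isolated from one another, and the lamination determines the ray.

\begin{thm}\label{unique}
If $\xi\le3$, then any two rays in $\T$ with the same minimal filling ending lamination are asymptotic. If they start at the same point, they coincide.
\end{thm}

\begin{pf}
By Theorem~\ref{exist} it is enough to prove the second statement.

For $\xi\le2$ the space $\Tb$ is Gromov hyperbolic~\cite{BF}, and we put $\mathcal A=\emptyset$. For $\xi=3$, let $\mathcal A$ be the family of the $\Tb_\alpha$, where $\alpha$ separates $\Sigma$ into two pieces with $\xi=1$. By (W5) and the theorem of Brock and Masur~\cite{BM}, $\Tb$ is strongly hyperbolic relative to $\mathcal A$. In both cases we have the following standard properties~\cite{DS,Dr}; see~\cite{Si} for the equivalence of the various definitions.
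\begin{description}
\item[(R1)] There are constants $\delta,\delta'$ with this property. Every geodesic triangle has a \emph{center} meeting all three sides, which is the closed $\delta$-neighborhood of a point or of a member of $\mathcal A$. The two sides issuing from any vertex first meet the center at points at most $\delta'$ apart.
\item[(R2)] Let $h$ be a quasi-geodesic. The geodesic with the same endpoints lies within $M$ of the union of $h$ and the members of $\mathcal A$ that come within $M$ of $h$. Here $M$ depends only on $\Sigma$ and the quasi-geodesic constants.
\end{description}

The \emph{shadow} of a subset of $\Tb$ is the set of curves having length at most $L$ somewhere on it, viewed in the curve graph of $\Sigma$. By (W5), taking shadows is coarsely Lipschitz. The members of $\mathcal A$ have uniformly bounded shadows, and hence so do all centers.

Let $r,r'$ be rays from $X$ with the same minimal filling ending lamination $\lambda$. Choose Bers curves $\beta_m$ at $r(t_m)$ and $\beta_m'$ at $r'(t_m')$ which converge in $\PML$ to measures supported on $\lambda$. By Klarreich's theorem~\cite{Kl}, both sequences converge to one point of the Gromov boundary of the curve graph. So the geodesics between $\beta_m$ and $\beta_m'$ in that graph eventually avoid any given bounded set.

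A hierarchy path~\cite{MM2,BM} joins $r(t_m)$ to $r'(t_m')$. It is a uniform quasi-geodesic whose shadow lies uniformly close to a curve graph geodesic between $\beta_m$ and $\beta'_m$. By (R2), the shadows of the segments $[r(t_m),r'(t_m')]$ also eventually avoid any bounded set.

Let $Q_m$ be a center of the triangle $X,r(t_m),r'(t_m')$. It meets the side opposite $X$ and has uniformly bounded shadow, so $d(X,Q_m)\to\infty$. By (R1) there are times $u_m,u_m'\to\infty$ with $d(r(u_m),r'(u_m'))\le\delta'$. Then $d(r(u_m),r'(u_m))\le2\delta'$. The function $d(r(t),r'(t))$ is convex and vanishes at zero, so it vanishes identically.
\end{pf}

We come to the main result. Write $\Delta^{k-1}$ for the spherical simplex of unit vectors in $\R^k$ with nonnegative coordinates.

\begin{thm}\label{main}
Let $\xi\ge4$ and $k=\lfloor\xi/2\rfloor$. There is a minimal filling, uniquely ergodic lamination $\lambda$ with the following property. From every $X\in\T$ there issue rays $r_v:[0,\infty)\to\T$, for $v\in\Delta^{k-1}$, such that
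\[
\lambda(r_v)=\lambda,\qquad
\lim_{t\to\infty}\frac{d(r_v(t),r_{v'}(t))}{t}=|v-v'|
\]
for all $v,v'$. The rays depend continuously on $v$, and they all converge to the same point of Thurston's boundary.
\end{thm}

\begin{pf}
Take the chain and the measured lamination $\mu$ of Proposition~\ref{twist}, and let $\lambda$ be the support of $\mu$.

First let $v$ have positive coordinates. They are all less than $1$, since $k\ge2$. For $j>1/\min_pv_p$, property (C1) gives
\[
a_jv_{p(j)}<a_j,\qquad a_jv_{p(j-1)}>b_{j-1}.
\]
By (C2), for $t$ near $a_j$ we therefore have
\[
G_{j-1}(tv)=F_j(tv)=G_j(tv).
\]
For these $j$, define $\gamma_v(t)=G_j(tv)$ when $a_j\le t\le a_{j+1}$. The pieces fit together without turning at the times $a_j$. By (C3), $\gamma_v$ is a broken geodesic of finite total turning.

By Proposition~\ref{straight}, the segments $[X,\gamma_v(t)]$ converge to a ray $r_v$ with $d(r_v(t),\gamma_v(t))=o(t)$. This ray lies in $\T$ by (W2).

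Let $v'$ also have positive coordinates. Since $F_j$ is isometric, for large $j$ we have
\[
d(\gamma_v(a_j),\gamma_{v'}(a_j))=d(F_j(a_jv),F_j(a_jv'))=a_j|v-v'| .
\]
The quotient $d(r_v(t),r_{v'}(t))/t$ is nondecreasing by convexity, and we have just found its limit along the sequence $a_j$. This proves the limit formula for such $v,v'$, together with
\begin{equation}\label{lip}
d(r_v(t),r_{v'}(t))\le t\,|v-v'| .
\end{equation}

The point $\gamma_v(a_j)$ lies in $\Tb_{e_j}$. By (\ref{mono}), the function $\ell_{e_j}/\ell_{e_j}(X)$ is at most $1$ on $[X,\gamma_v(a_j)]$. Along a subsequence, $e_j/\ell_{e_j}(X)$ converges to $\mu/\ell_\mu(X)$ in $\ML$. By the joint continuity in (W4),
\begin{equation}\label{bound}
\ell_\mu(r_v(t))\le\ell_\mu(X)\qquad\text{for all }t\ge0 .
\end{equation}

By (\ref{lip}) and completeness, the family of rays extends continuously to all of $\Delta^{k-1}$. The new rays lie in $\T$ by (W2). The inequalities (\ref{lip}) and (\ref{bound}) persist, and (\ref{lip}) carries the limit formula over to the closed simplex. Finally, (\ref{bound}) and Proposition~\ref{crit} show that every $r_v$ has ending lamination $\lambda$ and converges to $[\mu]$.
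\end{pf}

\begin{rmk}
Laminations with this property are dense in $\PML$, because the mapping class group acts minimally there~\cite{FLP}. The limit formula says that $\Delta^{k-1}$ embeds isometrically in the Tits boundary of $\Tb$. Any such simplex gives a $k$-dimensional Euclidean orthant in an asymptotic cone, so (W6) forces $k\le\lfloor(\xi+1)/2\rfloor$. The dimension in Theorem~\ref{main} is therefore optimal for even $\xi$. For odd $\xi\ge5$, we have not determined whether it can be raised by one.
\end{rmk}

Together the three theorems answer the question of the introduction.

\begin{cor}
Fix $X\in\T$, and consider the Weil-Petersson rays from $X$ whose ending lamination is minimal filling. The map $r\mapsto\lambda(r)$ takes them onto the set of all minimal filling laminations of $\Sigma$. It is injective if and only if $3g-3+n\le3$.
\end{cor}

\end{document}
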